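\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\Del}{\Delta_x}
\newcommand{\D}{{\rm d}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\ds}{\,{\rm d}s}
\newcommand{\osc}{{\rm osc}}
\newcommand{\Ov}[1]{\overline{#1}}

\begin{document}

\title{\bf Conditional regularity for the Navier--Stokes--Fourier system\\ in terms of the Mach number}
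\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a viscous, heat conducting ideal gas in three dimensions cannot become singular at low Mach number, except possibly on a wall. If a strong solution breaks down, then at some point the oscillation of the velocity is at least an absolute constant times the isothermal speed of sound in the dense part of the gas. No upper bound is imposed on the density, the temperature, or any derivative. In particular, a space periodic solution stays regular under any one of the following conditions:
\begin{itemize}
\item The maximal speed is below a universal fraction of the minimal speed of sound.
\item The velocity is uniformly continuous and the temperature stays away from zero.
\item The velocity is bounded and the entropy is bounded below.
\end{itemize}
The main step is a local estimate of the density, valid for an arbitrary equation of state.
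\end{abstract}

{\small \tableofcontents}

\section{Introduction}

Nash \cite{Nash} proposed to prove regularity of gas flows conditionally on the absence of gross singularities, such as infinite density or temperature. Several theorems of this type are now available, and they take the control of the density as a hypothesis. In the incompressible case, by contrast, it has been known since Leray \cite{Leray} that the amplitude of the velocity decides the matter.

We show that the density bound is a consequence of a condition on the amplitude of the velocity, measured in units of the speed of sound. The argument has four steps.

\begin{enumerate}
\item The time derivative of the potential of the momentum is the effective pressure, up to convective terms. The pressure dominates the density, and mass moves slowly. Summing over the scales of a backward cone, we find that the potential truncated at the scale $r$ is at most of order $\ep \log(1/r)$, where $\ep$ is the Mach number.

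\item A concentration of the density which is critical at the scale $r$ can be present only if the pressure has just delivered an impulse of a fixed size. Otherwise the gas would have expanded.

\item A concentration can be passed from one particle to another, and from one scale to another, so the impulses cannot be added along a particle path. We compare all concentrations at once by minimizing a penalized potential. This shows that a concentration at the scale $r$ requires a potential of size $\sigma \log(1/r)$, with $\sigma>0$ independent of $\ep$. For small $\ep$, the first step then bounds $r$ from below.

\item The resulting integrability of the density is subcritical. Energy estimates improve it to a uniform bound, after which a known continuation principle applies. Apart from the conservation of total energy, this is the only step that uses the equation for the temperature.
\end{enumerate}

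The results are stated in Section \ref{p}. Section \ref{N} contains the basic identities. The four steps are carried out in Sections \ref{P}, \ref{C}, \ref{L}, and \ref{R}, respectively.

\section{Problem formulation and main results}
\label{p}

\subsection{Navier--Stokes--Fourier system}

The unknowns are the density $\vr$, the absolute temperature $\vt$, and the velocity $\vu$. They solve
\begin{align}
\partial_t \vr + \Div(\vr \vu) &= 0, \label{p1}\\
\partial_t(\vr\vu) + \Div(\vr \vu\otimes\vu) + \Grad p &= \Div \mathbb{S}, \label{p2}\\
c_v\big(\partial_t(\vr\vt) + \Div(\vr\vt\vu)\big) - \kappa\Del\vt &= \mathbb{S}:\Grad\vu - p\,\Div\vu, \label{p3}
\end{align}
where $p=\vr\vt$,
\[
\mathbb{S} = \mu\Big(\Grad\vu+\Grad^t\vu - \frac23\Div\vu\,\mathbb{I}\Big) + \lambda\,\Div\vu\,\mathbb{I},
\]
and $\mu,\kappa,c_v>0$, $\lambda\ge0$ are constants. We put $\nu=\frac43\mu+\lambda$ and $D_t=\partial_t+\vu\cdot\Grad$. The spatial domain $\Omega$ is either the torus $\mathbb{T}^3$ or a smooth bounded domain in $\mathbb{R}^3$, in which case
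\begin{equation}\label{p4}
\vu|_{\partial\Omega}=0,\qquad \Grad\vt\cdot\mathbf{n}|_{\partial\Omega}=0.
\end{equation}
The initial data are smooth on $\Ov\Omega$, comply with \eqref{p4}, and have strictly positive density and temperature. There is then a unique strong solution on a maximal interval $[0,T_{\rm max})$, see \cite{ChoKim} and \cite[Section 6]{ABCF}. It satisfies $\vr,\vt>0$ and, for $\tau<T_{\rm max}$,
\[
\vr\in C([0,\tau];W^{1,6}),\quad (\vt,\vu)\in C([0,\tau];W^{2,2})\cap L^2(0,\tau;W^{2,6}),\quad \partial_t(\vt,\vu)\in L^2(0,\tau;W^{1,2}).
\]

\subsection{Blow--up criterion}

Let $T\le T_{\rm max}$ be finite and $x_0\in\Ov\Omega$. Set $Q_\delta=(T-\delta,T)\times(B_\delta(x_0)\cap\Omega)$ and
\begin{align*}
\osc(x_0) &= \lim_{\delta\to0}\ \sup\big\{|\vu(z)-\vu(z')|\ :\ z,z'\in Q_\delta\big\},\\
c_*(x_0) &= \lim_{\delta\to0}\ \inf\big\{\sqrt{\vt(z)}\ :\ z\in Q_\delta,\ \vr(z)\ge1/\delta\big\},
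\end{align*}
with $\inf\emptyset=\infty$. Both limits exist in $[0,\infty]$ by monotonicity. The number $c_*(x_0)$ is the least isothermal speed of sound in the gas whose density diverges at $(T,x_0)$. It is infinite if the density is bounded near that point.

\begin{Theorem}[{\bf NSF system -- Mach number criterion}]\label{Tmain}
There is an absolute constant $\ep_0>0$, independent of $\mu,\lambda,\kappa,c_v$, of $\Omega$, and of the data, with the following property. If $T=T_{\rm max}<\infty$, then at least one of the following occurs.
\begin{itemize}
\item {\bf Interior alternative.} There is $x_0\in\Omega$ such that
\begin{equation}\label{p5}
\osc(x_0)\ \ge\ \ep_0\,c_*(x_0).
\end{equation}
\item {\bf Boundary alternative.} There is $x_0\in\partial\Omega$ such that $\vr+|\vu|$ is unbounded in every $Q_\delta$.
\end{itemize}
\end{Theorem}

On the torus there is no boundary alternative, and we obtain the following.

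\begin{Corollary}[{\bf Conditional regularity without a density bound}]\label{Cmain}
Let $\Omega=\mathbb{T}^3$ and let $T\le T_{\rm max}$ be finite. Then $T<T_{\rm max}$ provided one of the following holds in $[0,T)\times\mathbb{T}^3$:
\begin{itemize}
\item[\rm(a)] $\sup|\vu|<\frac{\ep_0}{2}\inf\sqrt\vt$;
\item[\rm(b)] $\vu$ is uniformly continuous and $\inf\vt>0$;
\item[\rm(c)] $\vu$ is bounded and the entropy $c_v\log\vt-\log\vr$ is bounded below.
\end{itemize}
\end{Corollary}

Indeed, \eqref{p5} fails at every point in each case. In (a) this is immediate, in (b) we have $\osc=0<c_*$, and in (c) we have $\osc<\infty=c_*$.

\begin{Remark}
Condition \eqref{p5} is invariant under Galilean transformations and under the full two--parameter scaling group $(\vr,\vt,\vu)\mapsto(a\vr,b^2\vt,b\vu)(ab^2t,abx)$ of the system.
\end{Remark}

\begin{Remark}
Singularities do occur. Implosions were constructed by Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS} for barotropic fluids, and by Gu and Huang \cite{GuHuang} for \eqref{p1}--\eqref{p3} in $\mathbb{R}^3$. In these examples the velocity and the speed of sound diverge at the same rate.
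\end{Remark}

\begin{Remark}
The theorem does not bound the density at a no--slip wall. Nor does it decide whether boundedness of $\vu$ alone prevents blow--up. It shows that a periodic singularity with bounded velocity must involve a finite jump of the velocity or a temperature tending to zero, and in either case an entropy unbounded from below.
\end{Remark}

\subsection{A local estimate of the density}

Theorem \ref{Tmain} rests on a statement about \eqref{p1}, \eqref{p2} alone. Here $p$ is an arbitrary function: neither an equation of state, nor an energy equation, nor boundary conditions are assumed.

\begin{Theorem}[{\bf Local estimate -- general pressure}]\label{Tloc}
For each $q\in(3,\infty)$ there is $\ep(q)>0$, depending only on $q$, such that the following holds. Let $\vr>0$, $\vu$, $p$ be continuous in $[T-\delta,T)\times\Ov{B_\delta(x_0)}$, with $\Grad\vu\in L^1_{\rm loc}([T-\delta,T);C(\Ov{B_\delta(x_0)}))$, and let them solve \eqref{p1}, \eqref{p2} there in the sense of distributions. Suppose that, for some constants $c_s>0$, $K\ge0$, $\mathbf{V}\in\mathbb{R}^3$,
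\begin{equation}\label{p6}
p+K\ge c_s^2\vr,\qquad |\vu-\mathbf{V}|\le\ep(q)\,c_s,\qquad \sup_t\int_{B_\delta(x_0)}p\dx<\infty.
\end{equation}
Then there is $\delta'>0$ such that
\[
\sup_{T-\delta'<t<T}\|\vr(t,\cdot)\|_{L^q(B_{\delta'}(x_0))}<\infty.
\]
\end{Theorem}

\begin{Remark}
Smallness cannot be replaced by boundedness in \eqref{p6}. An explicit counterexample is given in Section \ref{Ex}.
\end{Remark}

Let us compare with earlier work. Sun, Wang, and Zhang \cite{SWZ} proved continuation under bounds on $\vr$, $1/\vr$, $\vt$, with a restriction on the viscosities. Feireisl, Wen, and Zhu \cite{FWZ} settled Nash's conjecture for the Cauchy problem without that restriction. For inhomogeneous boundary conditions, boundedness of $(\vr,\vt,\vu)$ suffices by Basari\'c, Feireisl, and Mizerov\'a \cite{BFM} and by Abbatiello, Basari\'c, Chaudhuri, and Feireisl \cite{ABCF}. The last paper is our starting point. The closest result is that of Huang and Li \cite{HL}, who need a bounded density and a Serrin condition on $\vu$. The criteria known to us that involve only the velocity, such as \cite{FNS,HLW}, require at least $\Div\vu\in L^1(0,T;L^\infty)$, which bounds the density directly through \eqref{p1}.

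The proof uses the following ideas from elsewhere:
\begin{itemize}
\item The transport identity \eqref{N3} and its commutator structure are due to Lions \cite{Lions}. Desjardins \cite{Des} used them for pointwise bounds of the density. See also Hoff \cite{Hoff} for the role of the effective pressure.
\item Testing the momentum equation by singular potentials to limit concentrations is a tool of the existence theory, see Frehse, Goj, and Steinhauer \cite{FGS} and Plotnikov and Weigant \cite{PW}.
\item In Section \ref{R} we use the velocity decomposition of \cite{SWZ} and the criterion of \cite{HL}.
\end{itemize}
The new part is the comparison of two logarithmic bounds on the potential in Sections \ref{P}--\ref{L}.

\section{Effective pressure and normalization}
\label{N}

\subsection{Two identities}

Let $P=p-\nu\,\Div\vu$. The divergence of \eqref{p2} reads
\begin{equation}\label{N1}
\partial_t\Div(\vr\vu)+\Div\Div(\vr\vu\otimes\vu)+\Del P=0.
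\end{equation}
Fix a radial function $\varphi\in C^\infty_c(B_2)$ with $\varphi\ge0$, $\int\varphi=1$, and $\varphi>0$ on $\Ov{B_1}$. Put
\[
\varphi_R(x)=R^{-3}\varphi(x/R),\qquad \Gamma_R=\frac{1}{4\pi|x|}-\frac{1}{4\pi|x|}*\varphi_R.
\]
Then $-\Del\Gamma_R=\delta_0-\varphi_R$, and $\Gamma_R$ is supported in $B_{2R}$ by Newton's theorem. The operators $\mathcal{T}_{ij}f=\partial_i\partial_j(\Gamma_R*f)$ are bounded on $L^m$ for $1<m<\infty$. Away from the origin their kernels are bounded by $C|x|^{-3}1_{B_{2R}}$.

Set $H=\Gamma_R*\Div(\vr\vu)$ and
\begin{equation}\label{N2}
\mathcal{C}=\sum_{i,j}\Big(\mathcal{T}_{ij}(\vr u_iu_j)-u_i\,\mathcal{T}_{ij}(\vr u_j)\Big).
\end{equation}
Convolving \eqref{N1} with $\Gamma_R$ gives $D_tH=P-\varphi_R*P-\mathcal{C}$. Since $\nu D_t\log\vr=P-p$, we obtain
\begin{equation}\label{N3}
D_t\big(\nu\log\vr-H\big)=-p+\varphi_R*P+\mathcal{C}
\end{equation}
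at points whose distance from the edge of the spatial domain exceeds $2R$. Before the time $T$ the flow is locally bi-Lipschitz and $H$ is a Sobolev function of $(t,x)$. Hence \eqref{N3} can be integrated along almost every particle path.

\subsection{Normalization}

In the setting of Theorem \ref{Tloc}, replace $(\vr,\vu,p)$ by
\[
\Big(\frac{\ell c_s}{\nu}\,\vr,\ \frac{\vu-\mathbf{V}}{c_s},\ \frac{\ell}{\nu c_s}(p+K)\Big)\Big(T+\frac{\ell t}{c_s},\ x_0+\ell x+\frac{\ell t}{c_s}\mathbf{V}\Big).
\]
For small $\ell>0$ these functions solve \eqref{p1}, \eqref{N1} with $\nu=1$ in $[-2,0)\times\Ov{B_5}$, and
\begin{equation}\label{N4}
|\vu|\le\ep,\qquad 0<\vr\le p,\qquad \sup_t\int_{B_5}p\dx\le E
\end{equation}
for some $E\ge1$. It suffices to prove that
\begin{equation}\label{N5}
\sup_{-1/4<t<0}\|\vr(t,\cdot)\|_{L^q(B_{1/4})}\le C(q,E)
\end{equation}
whenever $\ep\le1/2$ is small in terms of $q$. The threshold for $\ep$ must not depend on $E$.

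We assume \eqref{N4} until the end of Section \ref{End}. In that part of the paper, the positive constants $c$, $C$ depend only on $q$ unless another dependence is displayed.

\section{Potential estimates in backward cones}
\label{P}

The scales $r,h,R,R'$ run over the set $\mathcal{D}=\{1,\frac12,\frac14,\dots\}$. We work in the cone
\[
\mathcal{K}=\{(t,x)\ :\ t<0,\ d(t,x)>0\},\qquad d(t,x)=1+t-|x|.
\]

\subsection{Propagation of mass}

For $(t,x)\in\mathcal{K}$ define
\[
b_R=b_R(t,x)=R^{-2}\int_{B_{4R}(x)}\vr(t-R,y)\,\D y.
\]
Particles move with speed at most $\ep$. The mass in a ball at the time $t_2$ is therefore at most the mass at the time $t_1<t_2$ in the concentric ball whose radius is larger by $\ep(t_2-t_1)$. Consequently,
\begin{align}
\int_{B_{3R}(x)}\vr(s,y)\,\D y&\le R^2b_R&&\mbox{for } s\in[t-R,t],\label{P1}\\
\int_{B_{8R}(x)}\vr(s,y)\,\D y&\ge R^2b_R&&\mbox{for } s\in[t-2R,t-R],\ R\le1/8.\label{P2}
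\end{align}
As $p\ge\vr$, the second inequality yields
\begin{equation}\label{P3}
\int_{t-2R}^{t-R}(\varphi_{8R}*p)(s,x)\ds\ge c\,b_R\qquad\mbox{for } R\le1/8.
\end{equation}

\subsection{Truncated potentials}

The kernel $\psi_R=\Gamma_R-\Gamma_{R/2}=R^{-1}\psi_1(\cdot/R)$ is smooth and supported in $B_{2R}$. Define
\[
F_R=\psi_R*\Div(\vr\vu),\qquad G_R=\psi_R*\Div\Div(\vr\vu\otimes\vu),\qquad \Phi_r=\sum_{R>r}F_R.
\]
In particular $\Phi_1=0$. Moving the derivatives to the kernel, we see that
\begin{equation}\label{P4}
\big(|F_R|+R|\Grad F_R|+R|G_R|\big)(s,y)\le C\ep R^{-2}\int_{B_{2R}(y)}\vr(s,z)\,\D z.
\end{equation}
By \eqref{P1}, the right--hand side is at most $C\ep\,b_R(t,x)$ when $s\in[t-R,t]$ and $|y-x|\le R$.

The first lemma identifies the increments of $\Phi_h$ with the impulse of the pressure.

\begin{Lemma}\label{LA}
Let $(t,x)\in\mathcal{K}$, $h\in\mathcal{D}$, $t-h\le s_1\le s_2\le t$, and $|y-x|\le h$. Then
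\[
\Big|\Phi_h(s_2,x)-\Phi_h(s_1,y)-\int_{s_1}^{s_2}(\varphi_h*p)(s,x)\ds\Big|\le C\Big(Eh+\ep+\ep\sum_{R\ge h}\frac hR\,b_R(t,x)\Big).
\]
\end{Lemma}

\begin{proof}
Since $-\Del\psi_R=\varphi_{R/2}-\varphi_R$, equation \eqref{N1} gives
\[
\partial_t\Phi_h=\varphi_h*p-\varphi_h*\Div\vu-\varphi_1*P-\sum_{R>h}G_R.
\]
Here $|\varphi_h*\Div\vu|\le C\ep/h$ and $|\varphi_1*P|\le CE$. Integrate over $[s_1,s_2]$ at the point $x$. Then use \eqref{P4}, both for $G_R$ and for the difference $F_R(s_1,x)-F_R(s_1,y)$.
\end{proof}

\begin{Proposition}[{\bf Upper bound on the potential}]\label{PB}
If $\ep$ is small enough, then for all $(t,x)\in\mathcal{K}$ and $r\in\mathcal{D}$,
\begin{equation}\label{P5}
|\Phi_r(t,x)|+\sum_{R\ge r}b_R(t,x)\le C\Big(E+\ep\log\frac1r\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Write $\Sigma=\sum_{R\ge r}b_R$. By \eqref{P4}, $|\Phi_r(t,x)|\le C\ep\Sigma$, so only $\Sigma$ has to be estimated. We have $b_R\le64E$ for $R\ge1/8$, and may thus assume $r\le1/16$.

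For $R\le1/8$ put $g_R=\Phi_{8R}(t-R,x)$. If $R\le1/16$, then
\[
g_R-g_{2R}=\Phi_{8R}(t-R,x)-\Phi_{8R}(t-2R,x)+F_{16R}(t-2R,x).
\]
Lemma \ref{LA} with $h=8R$, together with \eqref{P3} and \eqref{P4}, gives
\[
g_R-g_{2R}\ge c\,b_R-C\Big(ER+\ep+\ep\sum_{R'\ge R}\frac{R}{R'}\,b_{R'}\Big).
\]
Sum over $r\le R\le1/16$. As $g_{1/8}=0$, the left--hand sides add up to $g_r$, and $|g_r|\le C\ep\Sigma$ by \eqref{P4}. The double sum is at most $2\Sigma$. Therefore
\[
c\,\Sigma\le C\Big(E+\ep\log\frac1r+\ep\Sigma\Big),
\]
and the last term is absorbed for small $\ep$.
\end{proof}

\section{The cost of compression}
\label{C}

For any radius $r>0$, we measure concentration by the scale invariant quantity
\[
a_r(t,x)=r^{1-3/q}\|\vr(t,\cdot)\|_{L^q(B_r(x))}.
\]
By inclusion of balls and by H\"older's inequality,
\begin{equation}\label{C1}
a_R\ge(R/r)^{1-3/q}a_r\quad\mbox{for }R\ge r,\qquad a_r(t,x)\ge c\,r^{-2}\int_{B_r(x)}\vr(t,y)\,\D y.
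\end{equation}

\begin{Proposition}[{\bf Concentration requires an impulse}]\label{PC}
There are $A\ge1$ and a power of two $L\ge16$, depending only on $q$, such that the following holds for all $\ep$ small in terms of $q$. Let $(t,x)\in\mathcal{K}$ and $Lr\le1$. Suppose that
\[
a_r(t,x)\ge A,\qquad a_{r/2}(s,y)\le A\quad\mbox{whenever } s\in[t-r,t],\ |y-x|\le5r.
\]
Then there is $s\in(t-r,t)$ such that
\[
\int_s^t(\varphi_{8r}*p)(s',x)\,\D s'=1\qquad\mbox{and}\qquad a_{Lr}(s,x)\ge A.
\]
\end{Proposition}

\begin{proof}
Passing to $(r\vr,\vu,rp)(t+r\,\cdot,x+r\,\cdot)$, we may take $r=1$ and $(t,x)=(0,0)$. This preserves the equations and the first two conditions in \eqref{N4}; the third will not be used. The constants below are independent of $A$, and we require $\ep A$ to be small. A covering argument gives
\begin{equation}\label{C2}
\|\vr(s,\cdot)\|_{L^q(B_5)}\le CA,\qquad -1\le s\le0.
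\end{equation}

\medskip
\noindent{\bf Step 1: a differential inequality.}
We use \eqref{N3} with $R=1$. Since $q>3$, it follows from \eqref{C2} that
\begin{equation}\label{C3}
\int_{B_5}\frac{\vr(s,z)}{|y-z|^2}\,\D z\le CA\qquad\mbox{for } y\in B_3.
\end{equation}
Thus $|H|\le C\ep A\le1/q$ in $[-1,0]\times B_3$.

The function $\eta(s,y)=\min\{1,(2-\ep s-|y|)_+\}$ is $1$-Lipschitz in $y$, is supported in $B_3$, and does not increase along particle paths. Set
\[
Y(s)=\int\eta^{q+1}\vr\,\big(\vr e^{-H}\big)^{q-1}\D y,\qquad Z(s)=\|\eta\vr\|_{L^{q+1}},\qquad g(s)=(\varphi_8*p)(s,0).
\]
The commutator of $\eta$ and $\mathcal{T}_{ij}$ has a kernel bounded by $C|y-z|^{-2}1_{|y-z|<2}$. Hence \eqref{C3} and the $L^{q+1}$ bound for $\mathcal{T}_{ij}$ imply
\[
\|\eta\,\mathcal{C}\|_{L^{q+1}}\le C\ep(Z+A).
\]
Moreover, $\varphi_1*P\le Cg+C\ep$ in $B_3$, because $p\ge0$ and $\varphi_8\ge c$ on $B_5$.

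Now differentiate $Y$ in Lagrangian coordinates. Using \eqref{N3}, $p\ge\vr$, and $Y\le CZ^q$, we find
\[
Y'\le(q-1)\int\eta^{q+1}\vr^qe^{-(q-1)H}\big(-\vr+Cg+C\ep+|\mathcal{C}|\big)\D y
\le-cZ^{q+1}+CgY+C\ep Z^q(Z+A).
\]
For small $\ep A$, Young's inequality bounds the last term by $\frac c2Z^{q+1}+C$. Consequently, $W=1+Y$ satisfies
\begin{equation}\label{C4}
(\log W)'\le C(g+1)-c\,W^{1/q}\quad\mbox{in }(-1,0),\qquad W(0)\ge A^q/e,\qquad W(-1)\le CA^q.
\end{equation}
The bound at $s=0$ holds since $\eta(0,\cdot)=1$ on $B_1$. The bound at $s=-1$ follows from \eqref{C2}.

\medskip
\noindent{\bf Step 2: choice of the time.}
By \eqref{C4}, there is $c_1=c_1(q)>0$ such that, for $s\in[-1,0]$,
\begin{equation}\label{C5}
\int_s^0g\,\D s'\le1\quad\Longrightarrow\quad W\ge c_1A^q\ \mbox{ on }[s,0].
\end{equation}
If the premise held for $s=-1$, integrating \eqref{C4} would give
\[
c\,c_1^{1/q}A\le C+\log\frac{W(-1)}{W(0)}\le C.
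\]
Fix $A$ so large that this is false and that $c_1A^q\ge2$. Then $\int_{-1}^0g>1$, so there is $s\in(-1,0)$ with $\int_s^0g=1$.

By \eqref{C5}, $Y(s)\ge c_1A^q/2$, whence $a_3(s,0)\ge cA$. In view of \eqref{C1} and $q>3$, we get $a_L(s,0)\ge A$ for a sufficiently large $L=L(q)$.
\end{proof}

\section{Local estimate of the density}
\label{L}

\subsection{A minimization problem}

Call $(t,x,r)\in\mathcal{K}\times\mathcal{D}$ a \emph{concentration} if $a_r(t,x)\ge A$. Define
\[
\mathcal{G}(t,x,r)=\Phi_r(t,x)+\sigma\log\frac{r}{d(t,x)^2},\qquad \sigma=\frac{1}{2\log L}<1.
\]
Fix $t_*\in(-1,0)$ and suppose there is a concentration with $t\le t_*$. The density is bounded up to the time $t_*$, so such concentrations involve only finitely many values of $r$. For each of them, $\Phi_r$ and $a_r$ are bounded and continuous, while $\mathcal{G}\to\infty$ as $d\to0$. Thus $\mathcal{G}$ attains its minimum over the concentrations with $t\le t_*$.

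The next lemma shows that the minimizer lies close to the lateral boundary of the cone, relative to its scale.

\begin{Lemma}\label{LM}
If $\ep$ is small in terms of $q$, there is $\omega=\omega(q,E)>0$ such that every minimizer $(t,x,r)$ satisfies
\[
r\ge\omega\,d(t,x)^{3/2}.
\]
\end{Lemma}

\begin{proof}
Write $d=d(t,x)\le1$ and $b_R=b_R(t,x)$, and assume $r<\omega d^{3/2}$. We shall find a concentration at an earlier time with a smaller value of $\mathcal{G}$. The parameters are chosen in the following order: a large $\beta=\beta(q)\ge1$, then $\ep=\ep(q)$, and finally $\omega=\omega(q,E)$.

\medskip
\noindent{\bf Case 1: $\max_{R\ge r}\,(r/R)^{1/2}b_R\ge\beta$.}
Let the maximum be attained at $R$. Then
\begin{equation}\label{L1}
b_R\ge\beta(R/r)^{1/2},\qquad b_{R'}\le(R'/R)^{1/2}b_R\quad\mbox{for all }R'\ge r.
\end{equation}
Proposition \ref{PB} gives $b_R\le CER^{-1/4}$. Together with \eqref{L1}, this yields
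\[
R\le(CE)^{4/3}r^{2/3}\le(CE)^{4/3}\omega^{2/3}d\le\frac{d}{16E}
\]
for small $\omega$. In particular, $8R\in\mathcal{D}$ and $d(t-2R,x)\ge d/2$. By \eqref{P2} and \eqref{C1},
\[
a_{8R}(t-2R,x)\ge c\,b_R\ge c\beta.
\]
Hence $(t-2R,x,8R)$ is a concentration if $\beta$ is large.

We compare the potentials. By \eqref{P4} and \eqref{L1},
\[
|\Phi_r(t,x)-\Phi_{8R}(t,x)|\le C\ep\sum_{r<R'\le8R}b_{R'}\le C\ep\,b_R.
\]
Lemma \ref{LA} with $h=8R$, combined with $p\ge0$, \eqref{P3}, \eqref{L1}, and $ER\le1$, gives
\[
\Phi_{8R}(t,x)-\Phi_{8R}(t-2R,x)\ge c\,b_R-C(1+\ep\,b_R).
\]
These constants do not depend on $\beta$. Since $R/r\le b_R^2$, we conclude for small $\ep$ that
\[
\mathcal{G}(t,x,r)-\mathcal{G}(t-2R,x,8R)\ge\frac c2\,b_R-C-\sigma\log\frac{32R}{r}\ge\frac c2\,b_R-C-\log(32\,b_R^2).
\]
As $b_R\ge\beta$, this is positive for large $\beta$, contradicting minimality.

\medskip
\noindent{\bf Case 2: $b_R\le\beta(R/r)^{1/2}$ for all $R\ge r$.}
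Take $\omega\le1/L$, so that $Lr\le1$. Let
\[
s\in[t-r,t],\qquad |y-x|\le5r,\qquad h\in\mathcal{D},\quad r/2\le h\le Lr.
\]
Then $d(s,y)\ge(1-6\omega)d$, so $(s,y)\in\mathcal{K}$. For $r\le R\le Lr$ we have $B_{2R}(y)\subset B_{3Lr}(x)$. Thus \eqref{P4} and \eqref{P1}, the latter at the scale $Lr$, give
\[
|\Phi_h(s,y)-\Phi_{8r}(s,y)|\le\sum_{r\le R\le Lr}|F_R(s,y)|\le C\ep L^2b_{Lr}\le C\ep.
\]
This applies in particular to $(s,y,h)=(t,x,r)$. The error in Lemma \ref{LA} at the scale $8r$ is at most $C(E\omega+\ep)$. Therefore
\begin{equation}\label{L2}
\mathcal{G}(t,x,r)-\mathcal{G}(s,y,h)\ge\int_s^t(\varphi_{8r}*p)(s',x)\,\D s'+\sigma\log\frac rh-C(\ep+E\omega).
\end{equation}
Choose $\ep$ and $\omega$ so that $C(\ep+E\omega)<\sigma\log2$. Note that $\sigma\log2<1/2$.

For $h=r/2$, the right--hand side of \eqref{L2} is positive. By minimality, none of the triples $(s,y,r/2)$ is a concentration. The hypotheses of Proposition \ref{PC} are therefore satisfied. It provides a concentration $(s,x,Lr)$ for which the integral in \eqref{L2} equals $1$. For this triple the right--hand side of \eqref{L2} exceeds $1-\sigma\log L-1/2=0$, which again contradicts minimality.
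\end{proof}

\subsection{Proof of Theorem \ref{Tloc}}
\label{End}

Decrease $\ep$ so that $C\ep\le\sigma/3$, where $C$ is the constant in \eqref{P5}. At a minimizer, Lemma \ref{LM} gives $r/d^2\ge\omega^{4/3}r^{-1/3}$. Hence, by \eqref{P5},
\[
\min\mathcal{G}\ge-CE+\Big(\frac\sigma3-C\ep\Big)\log\frac1r+\frac{4\sigma}{3}\log\omega\ge-C(q,E).
\]
This bound is independent of $t_*$, so $\mathcal{G}\ge-C(q,E)$ at \emph{every} concentration. For a concentration with $d(t,x)\ge1/2$, it follows that
\[
\sigma\log\frac1r-C(q,E)\ \le\ \Phi_r(t,x)\ \le\ CE+\frac\sigma3\log\frac1r.
\]
Thus $r\ge r_*(q,E)>0$.

Fix $r_0\in\mathcal{D}$ with $r_0<r_*$. Then $a_{r_0}(t,x)<A$ whenever $t<0$ and $d(t,x)\ge1/2$. Covering $B_{1/4}$ by balls of radius $r_0$ yields \eqref{N5}, and Theorem \ref{Tloc} is proved. \qed

\subsection{Necessity of the smallness condition}
\label{Ex}

For $t<0$ and $x\in\mathbb{R}^3$, let $r=|x|$ and $\xi=(t^2+r^2)^{1/2}$. Given $M>0$, set
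\[
\vr=M\Del\xi=M\,\frac{3t^2+2r^2}{\xi^3},\qquad \vu=\frac{t\,x}{3t^2+2r^2}.
\]
Then $\vr\vu=-M\Grad\partial_t\xi$, so \eqref{p1} holds. Since $\partial_t^2\xi=r^2/\xi^3$ and $\vu$ is radial, \eqref{p2} holds with
\[
p=\nu\,\Div\vu+M\Pi,\qquad \Pi=\frac{r^2}{\xi^3}-f(t,r)+2\int_r^\infty f(t,s)\frac{\D s}{s},\qquad f(t,r)=\frac{t^2r^2}{\xi^3(3t^2+2r^2)}.
\]
As $f\le r^2/(3\xi^3)$, the function $\Pi$ is strictly positive on $\{t\le0\}\setminus\{(0,0)\}$. It is also continuous there and homogeneous of degree $-1$, while $|\Div\vu|\le C/\xi$.

For large $M$, both $p$ and $\vr$ are therefore comparable to $M/\xi$. So $p/\vr$ lies between two positive constants, $\vu$ is bounded, and $\sup_t\int_{B_1}p\dx<\infty$. Nevertheless, $\|\vr(t,\cdot)\|_{L^q(B_\delta)}\to\infty$ as $t\to0$, for all $q>3$ and $\delta>0$. This example concerns Theorem \ref{Tloc} only; it is not claimed to solve \eqref{p3}.

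\section{Conditional regularity}
\label{R}

We return to a strong solution of \eqref{p1}--\eqref{p3}. We need the following special case of the theorem of Huang and Li \cite{HL}. Its periodic version is recorded in \cite[Section 2]{BLMSY}.

\begin{Proposition}[{\bf Continuation with bounded density and velocity}]\label{PHL}
If $T\le T_{\rm max}$ is finite and $\vr+|\vu|$ is bounded in $[0,T)\times\Omega$, then $T<T_{\rm max}$.
\end{Proposition}

We prove Theorem \ref{Tmain} with $\ep_0=\ep(13)$. Suppose that $T=T_{\rm max}<\infty$ and that neither alternative occurs. The total energy is conserved, so $\sup_t\int_\Omega p\dx<\infty$.

Given $x_0\in\Omega$, choose a finite $c_s<c_*(x_0)$ with $\osc(x_0)<\ep_0c_s$. For small $\delta$, the hypotheses \eqref{p6} hold with $q=13$, $K=c_s^2/\delta$, and $\mathbf{V}$ equal to any value of $\vu$ in $Q_\delta$. Thus Theorem \ref{Tloc} applies at $x_0$. Near each boundary point, $\vr$ and $\vu$ are bounded. By compactness of $\Ov\Omega$, there are $c_0,K,\ell>0$ such that, on $[0,T)$,
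\begin{equation}\label{R1}
\|\vu\|_\infty+\|\vr\|_{13}\le K,\qquad p+K\ge c_0\vr,\qquad \vr\le K\ \mbox{ where }{\rm dist}(x,\partial\Omega)\le3\ell.
\end{equation}
Here $\|\cdot\|_m$ denotes the norm of $L^m(\Omega)$, and the last condition is void on the torus.

By Proposition \ref{PHL}, we reach a contradiction once we show that $\vr$ is bounded. From now on, constants may depend on the coefficients, the data, $\Omega$, $T$, and the constants in \eqref{R1}.

\subsection{Energy estimates}

The specific energy $\mathcal{E}=c_v\vt+\frac12|\vu|^2$ satisfies
\[
\vr D_t\mathcal{E}=\Div(\kappa\Grad\vt+\mathbb{S}\vu-p\vu),
\]
with zero normal flux on $\partial\Omega$. Test this equation by $\mathcal{E}$, and \eqref{p2} by $\vu$. As $\vu$ is bounded, we get
\begin{align}
\frac{\D}{\D t}\int_\Omega\vr\,\mathcal{E}^2\dx+\frac{\kappa}{c_v}\|\Grad\mathcal{E}\|_2^2&\le C\big(\|\Grad\vu\|_2^2+\|p\|_2^2\big),\label{R2}\\
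\frac{\D}{\D t}\int_\Omega\vr|\vu|^2\dx+\mu\|\Grad\vu\|_2^2&\le C\|p\|_2^2.\label{R3}
\end{align}
The total mass is a positive constant and $\|\vr\|_2$ is bounded. Poincar\'e's inequality therefore gives $\|\mathcal{E}\|_6\le C(\|\Grad\mathcal{E}\|_2+\|\sqrt\vr\,\mathcal{E}\|_2)$. For any $M>0$,
\[
\|p\|_2^2\le CM\int_\Omega\vr\,\mathcal{E}^2\dx+C\|\vr1_{\vr>M}\|_3^2\,\|\mathcal{E}\|_6^2.
\]
By \eqref{R1}, $\|\vr1_{\vr>M}\|_3\to0$ as $M\to\infty$, uniformly in time. Add a large multiple of \eqref{R3} to \eqref{R2}, fix $M$ large, and apply Gr\"onwall's lemma. The result is
\begin{equation}\label{R4}
\int_0^T\Big(\|\Grad\vu\|_2^2+\|\vt\|_{W^{1,2}}^2+\|p\|_2^2\Big)\dt\le C.
\end{equation}

\subsection{A polynomial bound on the velocity gradient}

Fix $\tau<T$ and let $N=\max\{1,\max_{[0,\tau]\times\Ov\Omega}\vr\}$. We claim that
\begin{equation}\label{R5}
\int_0^\tau\|\Grad\vu\|_6^2\dt\le CN^2,
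\end{equation}
with $C$ independent of $\tau$ and $N$.

Let $\mathcal{L}=\mu\Del+(\nu-\mu)\Grad\Div$. Its inverse is taken with zero boundary values, or with zero mean on the torus. Following \cite{SWZ}, write $\vu=\vv+\vw$ with $\vv=\mathcal{L}^{-1}\Grad p$, so that $\mathcal{L}\vw=\vr D_t\vu$. Elliptic regularity gives
\begin{equation}\label{R6}
\|\Grad\vu\|_6\le C\big(\|p\|_6+\|\vr D_t\vu\|_2\big)\le C\big(N\|\vt\|_6+\sqrt N\,\|\sqrt\vr D_t\vu\|_2\big).
\end{equation}
Put $X=\mu\|\Grad\vw\|_2^2+(\nu-\mu)\|\Div\vw\|_2^2$. Testing the equation for $\vw$ by $\partial_t\vw=D_t\vu-\vu\cdot\Grad\vu-\partial_t\vv$, we obtain
\begin{equation}\label{R7}
X'+\|\sqrt\vr D_t\vu\|_2^2\le CN\|\Grad\vu\|_2^2+2\|\sqrt\vr\,\partial_t\vv\|_2^2.
\end{equation}

To estimate the last term, rewrite \eqref{p3} as
\[
c_v\partial_tp=\Div\mathbf{J}-\vu\cdot\mathcal{L}\vw,\qquad \mathbf{J}=\kappa\Grad\vt+\mathbb{S}\vu-(c_v+1)p\vu,\qquad \mathbf{J}\cdot\mathbf{n}|_{\partial\Omega}=0.
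\]
By duality, the $W^{2,m'}$ estimate for $\mathcal{L}$ implies $\|\mathcal{L}^{-1}\Grad f\|_m\le C\|f\|_{(W^{1,m'})^*}$ for $1<m<\infty$. Using this with $m=2$ and $m=7/3$, we find
\[
\|\sqrt\vr\,\partial_t\vv\|_2^2\le CN\|\mathbf{J}\|_2^2+C\|\vr\|_7\,\|\vu\cdot\mathcal{L}\vw\|_{(W^{1,7/4})^*}^2.
\]
The embedding $W^{1,7/4}\hookrightarrow L^3$ is compact. Hence, given $\alpha>0$, every $\zeta$ in the unit ball of $W^{1,7/4}$ splits as $\zeta_1+\zeta_2$, with $\|\zeta_1\|_3\le\alpha$ and $\|\zeta_2\|_{W^{1,\infty}}\le C_\alpha$. For $\zeta_1$ we use $\mathcal{L}\vw=\vr D_t\vu$. For $\zeta_2$ we integrate by parts, noting that $\zeta_2\vu$ vanishes on $\partial\Omega$. This gives
\[
\Big|\int_\Omega\zeta\,\vu\cdot\mathcal{L}\vw\dx\Big|\le C\alpha\|\vr\|_3^{1/2}\|\sqrt\vr D_t\vu\|_2+C_\alpha\big(1+\|\Grad\vu\|_2\big)\sqrt X.
\]
Fix $\alpha$ small, independently of $N$. Then \eqref{R7} becomes
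\[
X'+\frac12\|\sqrt\vr D_t\vu\|_2^2\le CN\big(\|\Grad\vu\|_2^2+\|\mathbf{J}\|_2^2\big)+C\big(1+\|\Grad\vu\|_2^2\big)X.
\]
By \eqref{R4} and Gr\"onwall's lemma, $\int_0^\tau\|\sqrt\vr D_t\vu\|_2^2\dt\le CN$. Together with \eqref{R4} and \eqref{R6}, this proves \eqref{R5}.

\subsection{Upper bound on the density}

We use \eqref{N3} with $R=\ell$, at points whose distance from $\partial\Omega$ exceeds $3\ell$. There $|H|+|\varphi_\ell*P|\le C$, by \eqref{R1} and the bound on $\int_\Omega p\dx$.

Interpolating between $L^\infty$ and $W^{1,6}\hookrightarrow C^{1/2}$, we get
\[
|\vu(t,x)-\vu(t,y)|\le C\|\Grad\vu\|_6^{1/2}|x-y|^{1/4}.
\]
The commutator \eqref{N2} is an integral against $\vu(t,y)-\vu(t,x)$. Therefore
\[
|\mathcal{C}(t,x)|\le C\|\Grad\vu\|_6^{1/2}\int_{B_{2\ell}(x)}\frac{\vr(t,y)}{|x-y|^{11/4}}\,\D y\le C\|\Grad\vu\|_6^{1/2},
\]
where we used $\|\vr\|_{13}\le K$ and $\frac{11}{4}\cdot\frac{13}{12}<3$. Consequently,
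\begin{equation}\label{R8}
D_t(\nu\log\vr-H)\le C+C\|\Grad\vu\|_6^{1/2}-c_0\vr.
\end{equation}

Let $\Lambda>2$, and suppose that $N/\Lambda$ exceeds $1$, $K$, and the maximum of the initial density. By continuity of $\vr$, there is a particle path along which \eqref{N3} is valid and $\vr>N/2$ at some time $t_1\le\tau$. Let $t_0<t_1$ be the last earlier time at which $\vr=N/\Lambda$ on this path. During $[t_0,t_1]$ the density of the particle is at least $N/\Lambda>K$, so by \eqref{R1} the particle stays at distance more than $3\ell$ from $\partial\Omega$.

Integrate \eqref{R8} along the path. Using \eqref{R5} and the inequality $(a-b)_+\le a^4/b^3$ for $a\ge0$, $b>0$, we obtain
\[
\nu\log\frac\Lambda2\le C_1+\int_0^\tau\Big(C\|\Grad\vu\|_6^{1/2}-\frac{c_0N}{\Lambda}\Big)_+\dt\le C_1+C\,\frac{\Lambda^3}{N},
\]
with $C_1$ and $C$ independent of $\Lambda$, $N$, and $\tau$. Fix $\Lambda$ so that $\nu\log(\Lambda/2)=C_1+1$. Then $N\le C\Lambda^3$.

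Thus $N$ is bounded independently of $\tau<T$. Proposition \ref{PHL} now gives $T<T_{\rm max}$, a contradiction. This proves Theorem \ref{Tmain}. \qed

\end{document}
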